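\documentclass[10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\bchi}{\bar\chi}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\operatorname{diag}}

\title[Ranks of Eigenspaces of Cyclotomic Class Groups]
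{A Logarithmic Bound for the Rank of Every Eigenspace of a Cyclotomic Class Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11R18, 11R29; Secondary 11F33, 11F80, 11R70}
\keywords{Iwasawa's cyclicity conjecture, Vandiver's conjecture, cyclotomic
fields, Eisenstein congruences, Galois deformations}

\begin{document}

\begin{abstract}
Decompose the $p$-class group of $\mathbb Q(\zeta_p)$ into its Galois
eigenspaces $A_j$. The conjectures of Vandiver and Iwasawa predict that each
$A_j$ has rank at most one, whereas the classical bounds valid for all $j$
have size $p^{1-o(1)}$. We prove that $A_j$ has rank at most
$\log_2((p+9)/12)$, for every odd prime $p$ and every $j$.
The reason is that a large eigenspace forces exponentially many congruences:
if $k$ is even and $A_{p-k}$, $A_{p+1-k}$ have ranks $s$, $t$, then at least
$2^t(2^s-1)$ cuspidal eigenforms of level one and weight $k$ are Eisenstein
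modulo $p$. It follows that $K_{4m+2}(\mathbb Z)$ has $O(\log m)$ generators.
We also obtain a logarithmic bound for every abelian field and every prime
$p\ge5$ not dividing its degree. The proof combines a graded presentation of
an ordinary deformation ring, a multiplicity estimate for that presentation,
and theorems of Skinner--Wiles, Pan and Newton--Thorne.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is an odd prime. Write $A$ for the Sylow $p$-subgroup of the
class group of $\Q(\zeta_p)$, and $\omega$ for the Teichm\"uller character
or its reduction modulo $p$. Then
\[
 A=\bigoplus_{j\bmod p-1}A_j,
\]
where the Galois group acts on $A_j$ through $\omega^j$. We study the ranks
$r_p(A_j)=\dim_{\F_p}A_j/pA_j$. Vandiver conjectured that $r_p(A_j)=0$ for
even $j$, and Iwasawa that $r_p(A_j)\le1$ for odd $j$; see \cite{Ku92}.
One has $A_0=A_1=A_{p-2}=0$, and reflection gives
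\begin{equation}\label{eq:reflection}
 r_p(A_k)\le r_p(A_{p-k})\qquad(k\text{ even});
\end{equation}
see \cite[Chapters 6 and 10]{Wa}. By the theorems of Herbrand and Ribet
\cite{Ri}, for even $k$ with $2\le k\le p-3$, the group $A_{p-k}$ is nonzero
exactly when $p$ divides the numerator of $B_k$.

Both conjectures hold for $p<2^{31}$ \cite{HHO}. For larger primes, the known
results concern special indices. Algebraic $K$-theory gives $A_{p-3}=0$
\cite{Ku92} and $A_{p-5}=0$ \cite{DEKM}, and it gives $A_{p-n}=0$ for odd $n$
when $p$ is extremely large in terms of $n$ \cite{So99}. Chen et al.\
\cite{Chen} showed that, for almost all $p$, the groups $A_k$ and $A_{p-k}$
vanish for even $k$ up to nearly $\sqrt p$. Guo and Tao \cite{GT} treated
the odd characters $\omega^j$ of a fixed order $d\ge4$. For almost all $p$
that admit such characters, they bounded the total order of these
eigenspaces by $p^{\varphi(d)/2-1}$. This gives vanishing for $d=4,6$ and
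cyclicity for $d=8,10,12$.

Much less is known for an arbitrary index. The theorem of Mazur and Wiles
\cite{MW}, combined with the archimedean size of Bernoulli numbers, gives
\[
 r_p(A_{p-k})\ll\frac{k\log k}{\log p},\qquad
 r_p(A_{p-k})\le\Bigl(\frac12+o(1)\Bigr)\varphi(d),
\]
where $k$ is even and $d$ is the order of $\omega^{p-k}$. For a typical $k$
both bounds have size $p^{1-o(1)}$, and we know of no earlier improvement of
this exponent. Our main result is logarithmic, and it has no exceptional
primes or indices.

\begin{theorem}\label{thm:rank}
For every odd prime $p$ and every even $k\ge2$,
\[
 r_p(A_k)\le r_p(A_{p-k})\le\log_2\Bigl(1+\frac k{12}\Bigr).
\]
In particular,
\[
 r_p(A_j)\le\log_2\frac{p+9}{12}\qquad\text{for every }j.
\]
\end{theorem}

\begin{corollary}\label{cor:generators}
\leavevmode
\begin{enumerate}
\item For every $n\ge1$, the $p$-class group of $\Q(\zeta_{p^n})$ is
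generated as a Galois module by at most $\log_2((p+9)/12)$ classes.
\item For every $n\ge1$, the $p$-rank of $K_{2n}(\Z)$ is at most
$\log_2((p+9)/12)$.
\item For every $m\ge0$, the group $K_{4m+2}(\Z)$ is generated by at most
$\max\{1,\log_2((m+7)/6)\}$ elements.
\end{enumerate}
\end{corollary}

These statements bound ranks and not orders, and they settle neither
conjecture. They come from a lower bound for the number of Eisenstein
congruences. Let $e_{p,k}$ be the number of normalized eigenforms
$f\in S_k(\SL_2(\Z),\overline{\Q}_p)$ such that
$a_\ell(f)\equiv1+\ell^{k-1}$ modulo the maximal ideal of
$\overline{\Z}_p$ for all primes $\ell\ne p$.

\begin{theorem}\label{thm:congruences}
For every odd prime $p$ and every even $k\ge4$,
\[
 e_{p,k}\ge2^{\,r_p(A_{p+1-k})}\bigl(2^{\,r_p(A_{p-k})}-1\bigr).
\]
\end{theorem}

The closest earlier work is that of Harder and Pink \cite{HP} and Kurihara
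\cite{Ku93}, who related these eigenspaces to the structure of the Eisenstein
Hecke algebra. Skinner and Wiles \cite{SW97} and Wake and Wang-Erickson
\cite{WWE} identified such algebras with deformation rings, under hypotheses
that make some of the relevant class groups trivial or cyclic. In Mazur's
setting of prime level, Calegari and Emerton \cite{CE} linked the number of
congruent forms to a class group. Theorem~\ref{thm:congruences} makes no
assumption on class groups, and its lower bound is exponential in their ranks.

We describe the idea. Put $s=r_p(A_{p-k})$. The ordinary deformations of
$\omega^{k-1}\oplus1$ have $r$ upper triangular coordinates $x_i$ and $s$
lower triangular coordinates $y_j$. They are subject to $r+s-1$ equations
with no linear terms modulo $p$. If $r=1$, we may set $x_1=1$. We are left
with $s$ equations of order at least two in $s$ unknowns, and a finite scheme
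of this kind has length at least $2^s$. Its points should be modular forms,
of which there are only about $k/12$. However, $r=1$ amounts to a case of
Vandiver's conjecture. When $r>1$, the reducible deformations fill a
projective space in characteristic $p$, and the scheme is neither finite nor
flat. We deal with this by moving the equations in a family that remains
proper, until the solutions can be counted by hand.

Several ingredients are borrowed. The count of relations follows Mazur
\cite{Ma}, and the grading is that of the generalized matrix algebras in
\cite{BC,WE}. The principle that a finite deformation ring with few relations
has points in characteristic zero is due to B\"ockle \cite{Bo} and Khare and
Wintenberger \cite{KW}; see \cite{EGPZ} for a recent account. The deep inputs
are the modularity and finiteness theorems of Skinner and Wiles \cite{SW99}
and Pan \cite{Pan}, and the vanishing of adjoint Selmer groups proved by
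Newton and Thorne \cite{NT}.

The method is not confined to conductor $p$. Put
$\Psi(M)=M\prod_{q\mid M}(1+1/q)$, the product being over primes.

\begin{theorem}\label{thm:abelian}
Let $F$ be an abelian number field of conductor $M$, and let $p\ge5$ be a
prime not dividing $[F:\Q]$. Every $\Gal(F/\Q)$-eigenspace of
$\Cl(F)\otimes\overline{\F}_p$ has dimension at most $\log_2(p\Psi(M))$.
Hence the $p$-class group of $F$ is generated as a Galois module by at most
$\log_2(p\Psi(M))$ classes.
\end{theorem}

Section~\ref{sec:mult} contains the commutative algebra.
Section~\ref{sec:def} presents the deformation ring and derives the results
above. Appendix~\ref{app:split} treats characters that are trivial at $p$;
it is needed only for Theorem~\ref{thm:abelian}.

\section{The multiplicity estimate}\label{sec:mult}

Let $\F$ be a finite field of characteristic $p$, let $\cO$ be its ring of
Witt vectors, and put $E=\cO[1/p]$. The letter $W$ denotes a power series ring
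over $\cO$ in finitely many variables. For a $W$-scheme $Y$ and
$w\in\Spec W$, we write $Y_w$ for the fibre over the residue field
$\kappa(w)$. We begin with a form of the conservation of number.

\begin{lemma}\label{lem:conservation}
Let $C$ be a complete Noetherian local $W$-algebra with residue field $\F$.
Let $X$ be a projective $C$-scheme whose local rings at closed points are
regular of dimension $\dim W+n$. Let $Y\subseteq X$ be a closed subscheme
locally defined by $n$ equations. Assume that the fibre of $Y$ over the closed
point of $\Spec W$ maps into the closed point of $\Spec C$. Then the
scheme-theoretic image of $Y$ in $\Spec C$ is finite over $W$. If some fibre
$Y_{w_0}$ is finite, then for every $w\in\Spec W$,
\[
 \sum_{\xi\text{ isolated in }Y_w}\dim_{\kappa(w)}\cO_{Y_w,\xi}
 \le\deg Y_{w_0}.
\]
\end{lemma}

\begin{proof}
Let $\Spec C'$ be the image. The map $Y\to\Spec C'$ is projective and
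surjective, so $C'/\fm_WC'$ is Artinian. By completeness, $C'$ is finite over
$W$. In particular, $Y$ is proper over $W$.

Let $\xi$ be an isolated point of $Y_w$, let $Z$ be its closure, and let
$\xi_0$ be a closed point of $Z$. The field $\kappa(\xi)$ is finite over
$\kappa(w)$, so the dimension inequality \cite[Theorem 15.5]{Mat} gives
$\dim\cO_{Z,\xi_0}\le\dim W/w$. As $\cO_{X,\xi_0}$ is regular,
\[
 \dim\cO_{X,\xi}=\dim W+n-\dim\cO_{Z,\xi_0}\ge\dim W_w+n.
\]
The $n$ equations, together with a regular system of parameters of $W_w$,
generate an ideal primary to the maximal ideal of the regular ring
$\cO_{X,\xi}$. Hence equality holds, and these elements form a regular
sequence. The parameters of $W_w$ are therefore a regular sequence on
$\cO_{Y,\xi}$, so $Y$ is flat over $W$ at $\xi$.

It follows that $Y$ is finite and flat over a neighbourhood of $w_0$, and
that its generic fibre has degree $\deg Y_{w_0}$. After base change to the
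completion of $W_w$, the isolated points of $Y_w$ form the closed fibre of an
open and closed subscheme that is finite and flat. Its degree is at most the
degree of the generic fibre.
\end{proof}

Let $r,s\ge1$. In $W[[x_1,\dots,x_r,y_1,\dots,y_s]]$, give each $x_i$ weight
$1$, each $y_j$ weight $-1$, and $W$ weight $0$. Let $P^W_m$ consist of the
series all of whose monomials have weight $m$, and put
\[
 P^W=\bigoplus_{m\in\Z}P^W_m,\qquad
 X_W=\Proj\bigoplus_{m\ge0}P^W_m .
\]
The ring $P_0^W$ is the completion of $W[x_iy_j]$ at the ideal
$(\fm_W,x_iy_j)$, and each $P_m^W$ is a finite $P_0^W$-module. Let $I$ be the
ideal generated by all the products $x_iy_j$. We use two facts.

\begin{enumerate}
\item[(X1)] The scheme $X_W$ is projective over $P_0^W$. Its local rings at
closed points are regular of dimension $\dim W+r+s-1$.
\item[(X2)] The map $X_W\to\Spec P_0^W$ is an isomorphism outside $V(I)$.
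The inverse image of $V(I)$ is $\{y=0\}=\mathbb P^{r-1}_W$.
\end{enumerate}
Indeed, $X_W$ is the base change to $P^W_0$ of the analogous scheme made from
polynomials. In that scheme, the chart $x_i\ne0$ is the affine space over $W$
with coordinates $x_l/x_i$ $(l\ne i)$ and $x_iy_j$. The base change preserves
the completed local rings at the points over the closed point of
$\Spec P_0^W$, which gives (X1). Where $x_iy_j$ is invertible we have
$x_l/x_i=x_ly_j/x_iy_j$, which gives (X2).

\begin{proposition}\label{prop:multiplicity}
Let $f_1,\dots,f_{r-1}\in P_1^\cO$ and $g_1,\dots,g_s\in P_{-1}^\cO$, and let
$R=\bigoplus_mR_m$ be the quotient of $P^\cO$ by these elements. Assume that
\begin{enumerate}
\item[(a)] the linear forms $f_i(x,0)$ and $g_j(0,y)$ are divisible by $p$;
\item[(b)] the $f_i(x,0)$ are linearly independent over $E$, and so are the
$g_j(0,y)$;
\item[(c)] $R_0$ is finite over $\cO$.
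\end{enumerate}
Let $B$ be the product of those local factors of $R_0[1/p]$ in which $I$
generates the unit ideal. Then
\[
 \dim_EB\ge2^{r-1}(2^s-1).
\]
\end{proposition}

\begin{proof}
Enlarging $\F$ changes neither the hypotheses nor $\dim_EB$. We may thus
choose a linear form $\mu\in\cO[y_1,\dots,y_s]$ whose coefficients have
$\F_p$-linearly independent images in $\F$. Take $W=\cO[[u,v]]$, and let
$Y\subseteq X_W$ be defined by
\[
 F_i=f_i+vx_i-ux_i^2\mu(y)\quad(1\le i<r),\qquad
 G_j=g_j+vy_j-ux_ry_j^2\quad(1\le j\le s).
\]
These series are homogeneous of weights $1$ and $-1$, so they give $r+s-1$
equations on each chart. The fibre $p=u=v=0$ of $Y$ lies over
$\Spec(R_0/pR_0)$, which is a single point by (c). Hence
Lemma~\ref{lem:conservation} applies, with $C=P_0^W$. We compare the fibres
at the primes $w_0=(u,v)$ and $w=(p)$ of $W$.

By (X2), the part of $Y_{w_0}$ outside $V(I)$ is $\Spec B$. By (b), the rest
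is a single point: we have $y=0$, and $x$ is the common zero of the $r-1$
independent linear forms $f_i(x,0)$. Choose $l$ with $x_l\ne0$ at this point.
The $x_lg_j$ are linear combinations of $x_ly_1,\dots,x_ly_s$, with a
coefficient matrix that is invertible at the point, again by (b). Thus $y=0$
in the local ring, and the point is reduced and $E$-rational. We obtain
\begin{equation}\label{eq:degree-zero}
 \deg Y_{w_0}=1+\dim_EB.
\end{equation}

The fibre $Y_w$ is finite as well. Outside $V(I)$ this follows from (X2) and
the first assertion of Lemma~\ref{lem:conservation}. Over $V(I)$, assumption
(a) reduces the equations to $vx_i=0$ for $i<r$, which define one point.

We now construct points of $Y_w$. Let $\Omega$ be an algebraic closure of
$\F((u))$, so that $\kappa(w)$ embeds in $\Omega((v))$. We look for solutions
with
\[
 x_r=1,\qquad y_j=\frac vu\eta_j,\qquad
 x_1,\dots,x_{r-1},\eta_1,\dots,\eta_s\in\Omega[[v]].
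\]
Every homogeneous series converges $v$-adically at such a point, because it
has only finitely many monomials of each degree in $y$. Let $f_i^*$ and
$g_j^*$ be the cubic parts of $f_i$ and $g_j$ modulo $p$. Their bidegrees in
$(x,y)$ are $(2,1)$ and $(1,2)$. By (a), the series $v^{-1}F_i$ and
$uv^{-2}G_j$ lie in $\Omega[x,\eta][[v]]$. Modulo $v$, they give the system
\begin{equation}\label{eq:model}
 x_i\bigl(1-x_i\mu(\eta)\bigr)+t f_i^*(x,\eta)=0,\qquad
 \eta_j(1-\eta_j)+t g_j^*(x,\eta)=0,
\end{equation}
with $t=u^{-1}$.

Regard \eqref{eq:model} as a system over $\F[t]$, and first put $t=0$. Then
$\eta\in\{0,1\}^s$. If $\eta=0$, then $x_i=0$ for all $i<r$. If $\eta\ne0$,
then $\mu(\eta)\ne0$, and each $x_i$ with $i<r$ is either $0$ or
$\mu(\eta)^{-1}$. The number of solutions is therefore
\[
 \nu=1+2^{r-1}(2^s-1).
\]
At each of them, the Jacobian matrix is triangular with diagonal entries
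$\pm1$. By Hensel's lemma, they lift to $\nu$ distinct nonsingular solutions
over $\F[[t]]$. A nonsingular solution of a square polynomial system over
$\F(t)$ is algebraic over $\F(t)$. Consequently, \eqref{eq:model} has at least
$\nu$ nonsingular solutions in every algebraically closed extension of
$\F(t)$. In particular, this holds in $\Omega$ with $t=u^{-1}$.

A second application of Hensel's lemma lifts these solutions to
$\Omega[[v]]$. They give $\nu$ distinct $\Omega((v))$-points of $Y_w$, so
$\deg Y_w\ge\nu$. Lemma~\ref{lem:conservation} and \eqref{eq:degree-zero} now
give $1+\dim_EB\ge\nu$.
\end{proof}

\section{The deformation ring and class groups}\label{sec:def}

For a continuous character $\theta:G_\Q\to\F^\times$, let $s(\theta)$ be the
dimension of the space of everywhere unramified classes in
$H^1(\Q,\F(\theta))$. Suppose that $\theta$ factors through an abelian field
$F$ of degree prime to $p$. By inflation--restriction and class field theory,
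$s(\theta)$ is the dimension of the $\theta$-eigenspace of $\Cl(F)\otimes\F$.
In particular, $s(\omega^j)=r_p(A_j)$.

Until the proofs of the main theorems, we assume that
\begin{equation}\label{eq:standing}
 p\ge5,\qquad \theta\text{ is odd},\qquad \theta\ne\omega,\qquad\theta^2\ne1.
\end{equation}
Put $\bchi=\theta^{-1}$, and write $\bchi=\bar\psi\omega^{k-1}$, where $k\ge3$
and $\bar\psi$ has conductor $N$ prime to $p$. Let $\psi$ be the
Teichm\"uller lift of $\bar\psi$, let $\eps$ be the $p$-adic cyclotomic
character, and put
\[
 \chi=\psi\eps^{k-1}.
\]
Let $K$ be the field cut out by $\psi$ and $\omega$. Let $\Gamma$ be the
Galois group over $\Q$ of the maximal extension of $K$ unramified outside $p$.
The inertia groups of $\Gamma$ away from $p$ have order prime to $p$. Let
$G_p=G_{\Q_p}$, with inertia group $I_p$, and fix a decomposition map
$G_p\to\Gamma$. Since $\Q$ has no unramified extension,
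\begin{equation}\label{eq:trivial}
 \text{a character of $\Gamma$ with pro-$p$ image that kills $I_p$ is trivial.}
\end{equation}
We write $H^i_c$ for the cohomology of $\Gamma$ relative to $G_p$. It fits
into the long exact sequence
$\cdots\to H^i_c\to H^i(\Gamma,\cdot)\to H^i(G_p,\cdot)\to H^{i+1}_c\to\cdots$.
Dimensions over $\F$ are denoted by $h^i$ and $h^i_c$.

\begin{lemma}\label{lem:cohomology}
\leavevmode
\begin{enumerate}
\item We have $h^1(\Gamma,\F)=1$ and $h^2(\Gamma,\F)=0$. For
$\eta\in\{\bchi,\theta\}$, we have $h^2(\Gamma,\eta)=h^1(\Gamma,\eta)-1$.
\item If $\theta|_{G_p}\ne1$, then $h^1_c(\theta)=h^2_c(\theta)=s(\theta)$.
\item The space $H^1(\Gamma,E(\chi))$ has dimension one. Restriction to $G_p$
is injective on $H^1(\Gamma,E(\psi^{\pm1}\eps^{1-k}))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be the set of primes dividing $Np$, and let $j$ be the inclusion of
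$\Spec\Z[1/Np]$ in $\Spec\Z[1/p]$. Since $p\nmid[K:\Q]$, a finite
$p$-primary $\Gamma$-module $V$ satisfies
\[
 H^i(\Gamma,V)=H^i_{\text{\'et}}(\cO_K[1/p],V)^{\Gal(K/\Q)}
 =H^i_{\text{\'et}}(\Z[1/p],j_*V).
\]
For $V=\F$, this is $H^i(G_{\Q,\{p\}},\F)$. Now let $V$ be given by a
character $\psi^{\pm1}\eps^m$. Inertia at each $q\mid N$ acts through a
nontrivial character of order prime to $p$. Hence the local cohomology at $q$
vanishes, and $H^i(\Gamma,V)=H^i(G_{\Q,S},V)$. Passing to the limit gives the
same statement over $E$. We may therefore use Tate's Euler characteristic
formulas and Poitou--Tate duality \cite[Chapters VII and VIII]{NSW}.

The group $H^1(\Gamma,\F)$ comes from the cyclotomic $\Z_p$-extension. The
global Euler characteristic is $0$ for $\F$ and $-1$ for an odd character.
This proves (1).

In (2), we have $H^0(G_p,\theta)=0$, so every unramified class in
$H^1(G_p,\theta)$ is zero. Thus $H^1_c(\theta)$ is the space of everywhere
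unramified classes. The local and global Euler characteristics of $\theta$
are both $-1$, so the relative one is $0$. Finally, $H^0_c(\theta)=0$, and
$H^3_c(\theta)$ is dual to $H^0(\Gamma,\omega\theta^{-1})=0$.

Soul\'e \cite{So79} proved that $H^2_{\text{\'et}}(\cO_K[1/p],\Q_p(m))=0$ for
$m\ge2$. The case $m=k-1$ gives $H^2(\Gamma,E(\chi))=0$, and hence the first
assertion of (3). The kernel in the second assertion is dual to a subspace of
$H^2(\Gamma,E(\psi^{\mp1}\eps^k))$, which vanishes by the case $m=k$.
\end{proof}

By a \emph{graded local ring} we mean the quotient of a power series ring over
$\cO$, in finitely many variables with integer weights, by an ideal generated
by homogeneous series. A matrix
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ over such a ring
is \emph{homogeneous} if $a,b,c,d$ have weights $0,1,-1,0$. Such matrices are
closed under multiplication.

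Fix $\gamma_0\in\Gamma$ with $\bchi(\gamma_0)\ne1$, chosen in the image of
$G_p$ if $\theta|_{G_p}\ne1$. A \emph{lift} is a continuous homomorphism
$\rho=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ from $\Gamma$
to the invertible homogeneous matrices over a graded local ring, such that
\[
 \rho\equiv\diag(\bchi,1)\pmod\fm,\qquad\det\rho=\chi,\qquad
 b(\gamma_0)=c(\gamma_0)=0.
\]
When $\theta|_{G_p}\ne1$, we call a lift \emph{ordinary} if $c(G_p)=0$ and
$d(I_p)=1$.

On $G_K$, every lift has pro-$p$ image. All lifts therefore factor through one
topologically finitely generated quotient of $\Gamma$. Assign generic
homogeneous matrices to a finite set of generators. The relations of the
group, and all the conditions above, are then homogeneous equations. Hence
there are a universal lift, over a graded local ring $\widehat U$, and a
universal ordinary lift, over a graded local ring $\widehat R$. Both rings are
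topologically generated by matrix entries.

\begin{proposition}\label{prop:presentation}
Put $r=h^1(\Gamma,\bchi)$, $r'=h^1(\Gamma,\theta)$ and $s=s(\theta)$. Fix
$\tau\in I_p$ with $\eps(\tau)=1+p$. There are graded presentations
\begin{align*}
 \widehat U&=\cO[[z,x_1,\dots,x_r,y_1,\dots,y_{r'}]]/
 (f_1,\dots,f_{r-1},g_1,\dots,g_{r'-1}),\\
 \widehat R&=\cO[[x_1,\dots,x_r,y_1,\dots,y_s]]/
 (f_1,\dots,f_{r-1},g_1,\dots,g_s),
\end{align*}
the second when $\theta|_{G_p}\ne1$. In each of them, $x_i$ and $f_i$ have
weight $1$, while $y_j$ and $g_j$ have weight $-1$, and all relations lie in
$(p)+\fm^2$. The variables map to $x_i=b(\gamma_i)$, $y_j=c(\delta_j)$ and
$z=d(\tau)-1$, for suitable $\gamma_i,\delta_j\in\Gamma$.
\end{proposition}

\begin{proof}
Let $D$ be either ring. Its reduced cotangent space $\fm/(p,\fm^2)$ is spanned
by the entries $b(\gamma)$, $c(\gamma)$ and $d(\gamma)-1$. The part of weight
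$m$ is dual to the space of lifts of the relevant type over $\F[e]/(e^2)$,
with $e$ of weight $m$. As $\bchi(\gamma_0)\ne1$, each class in
$H^1(\Gamma,\bchi^{\pm1})$ has exactly one cocycle vanishing at $\gamma_0$.
For $m=1,0,-1$, these spaces are therefore
\[
 H^1(\Gamma,\bchi),\ H^1(\Gamma,\F),\ H^1(\Gamma,\theta)
 \quad\text{for }\widehat U,\qquad
 H^1(\Gamma,\bchi),\ 0,\ H^1_c(\theta)\quad\text{for }\widehat R.
\]
The zero comes from \eqref{eq:trivial}. A generator of $H^1(\Gamma,\F)$ is
nonzero on $\tau$. We obtain a graded surjection $\widehat P\to D$ from the
stated power series ring, with kernel $J\subseteq(p)+\fm^2$.

It remains to bound the part of $J/\fm J$ of weight $m$. A nonzero linear form
$\lambda$ on this part defines a graded quotient $D_\lambda$ of $\widehat P$.
It is an extension of $D$ by an ideal $\F e$, where $e$ has weight $m$ and
$\fm e=0$. Lift the functions $b,c,d$ continuously and homogeneously to
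$D_\lambda$, lifting the value $0$ to $0$ and the value $1$ to $1$. Put
$a=(\chi+bc)/d$.

The failure of the lifted matrices to multiply correctly is a $2$-cocycle with
values in $\ad^0(\bchi\oplus1)$. By homogeneity, it takes values in
$\F(\bchi)$, $\F$ or $\F(\theta)$ for $m=1,0,-1$, respectively, and it is zero
for every other $m$. If $D=\widehat R$ and $m=-1$, the cocycle vanishes on
$G_p\times G_p$, and we take its class in $H^2_c(\theta)$. In the other cases
we take its class in the cohomology of $\Gamma$. The class depends linearly on
$\lambda$.

Suppose that the class is zero. A homogeneous cochain then corrects our
matrices to a homomorphism of determinant $\chi$. We check that the remaining
conditions can be met. For $m=\pm1$, we subtract a coboundary to arrange that
$b(\gamma_0)=c(\gamma_0)=0$. If $D=\widehat R$ and $m=-1$, the vanishing of
the relative class allows us to choose a cochain that is zero on $G_p$; this
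preserves $c(G_p)=0$. If $D=\widehat R$ and $m=0$, then $d|_{G_p}$ is a
character that sends $I_p$ into $1+\F e$. By local class field theory, it
agrees on $I_p$ with a character $\beta:\Gamma\to1+\F e$ of the cyclotomic
$\Z_p$-extension. We multiply by $\diag(\beta,\beta^{-1})$. Conditions on
entries of weight different from $m$ are unaffected in every case.

By universality, we obtain a section $D\to D_\lambda$. It is surjective,
because the two rings have the same reduced cotangent space. This contradicts
$e\ne0$. Thus $\lambda$ is determined by its class, and
Lemma~\ref{lem:cohomology} gives the stated numbers of relations, after adding
zero relations if necessary.
\end{proof}

The weight zero parts $U_0$ and $R_0$ of these rings are topologically
generated by the values of the trace $T=a+d$. Indeed, $a(\gamma_0)$ and
$d(\gamma_0)$ are recovered from $T(\gamma_0)$ and $\chi(\gamma_0)$ by
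Hensel's lemma, and
\begin{equation}\label{eq:traces}
 a(\gamma)=\frac{T(\gamma_0\gamma)-d(\gamma_0)T(\gamma)}
 {a(\gamma_0)-d(\gamma_0)},\qquad
 b(\gamma)c(\delta)=a(\gamma\delta)-a(\gamma)a(\delta).
\end{equation}

We now state the results that we quote. Pan proves that the universal ring of
ordinary pseudodeformations of $1+\bchi$ with determinant $\chi$, unramified
outside a fixed finite set, is finite over the Iwasawa algebra. This is
\cite[Theorem 5.1.1]{Pan} when $\bchi|_{G_p}\ne1$, and the theorem of
\cite[\S6.1]{Pan} when $\bchi|_{G_p}=1$; both are restated in
\cite[Theorems 4.1.1 and 4.1.2]{Zh}. The Iwasawa algebra acts through the
restriction to $I_p$ of one of the two local characters. In a fixed weight it
therefore acts through $\cO$, and we obtain part (1) of the next theorem.

\begin{theorem}\label{thm:inputs}
\leavevmode
\begin{enumerate}
\item \textup{(Pan.)} Let $C$ be a complete Noetherian local $\cO$-algebra
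with finite residue field. Let $T:\Gamma\to C$ be continuous, with reduction
$1+\bchi$. Suppose that $T$ is the trace of a two-dimensional representation
of determinant $\chi$ over a ring containing $C$. Suppose also that this
representation is upper triangular on $G_p$, and that its lower right entry
there is a continuous unramified $C$-valued lift of the trivial character.
Then the closed $\cO$-subalgebra generated by $T(\Gamma)$ is finite over $\cO$.
\item \textup{(Skinner--Wiles \cite{SW99}, Pan \cite[Theorem 1.0.2]{Pan}.)}
Let $\rho:G_\Q\to\GL_2(\overline{\Q}_p)$ be continuous, irreducible, odd,
unramified almost everywhere and residually reducible. If $\rho$ is de Rham at
$p$ with distinct Hodge--Tate weights, then it comes from a cuspidal eigenform,
up to twist.
\item \textup{(Newton--Thorne \cite[Theorem B]{NT}.)} If $f$ is a newform of
weight at least $2$ without complex multiplication, then
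$H^1_f(\Q,\ad\rho_f)=0$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:points}
Let $E'/E$ be finite. Let $\rho:\Gamma\to\GL_2(E')$ be continuous and
absolutely irreducible, with determinant $\chi$ and with trace congruent to
$1+\bchi$. Suppose that $\rho|_{G_p}$ has an unramified quotient of rank one.
Then $\rho\simeq\rho_f$ for a newform $f\in S_k(N,\psi)$. Moreover, let
$\rho'$ be a deformation of $\rho$ to $E'[e]/(e^2)$ with determinant $\chi$,
such that $\rho'|_{G_p}$ has an unramified free quotient of rank one. Then
$\rho'$ is the trivial deformation.
\end{lemma}

\begin{proof}
On $G_p$, both $\rho$ and $\rho'$ are extensions of an unramified
representation by the $(k-1)$st Tate twist of an unramified representation.
For unramified $V$ and $k-1\ge2$, the spaces $H^1_f(\Q_p,V(k-1))$ and
$H^1(\Q_p,V(k-1))$ both have dimension $\dim V$. Hence $\rho$ and $\rho'$ are
crystalline at $p$.

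For $q\mid N$, the image of the inertia group $I_q$ has order prime to $p$.
The congruence for the trace therefore gives $\rho|_{I_q}\simeq\psi\oplus1$,
and $\rho$ has conductor $N$. By Theorem~\ref{thm:inputs}(2) and local--global
compatibility \cite{Ca,Sa}, the representation $\rho$ comes from a newform $f$
of weight $k$, level $N$ and character $\psi$.

If $f$ had complex multiplication by a quadratic character $\delta$, then
$\delta\oplus\delta\bchi\simeq1\oplus\bchi$. This would give $\bchi=\delta$,
contrary to \eqref{eq:standing}. The class of $\rho'$ is crystalline at $p$.
It is unramified at every other prime, since inertia there acts through a
finite group. It thus lies in $H^1_f(\Q,\ad\rho_f)$, which vanishes by
Theorem~\ref{thm:inputs}(3).
\end{proof}

\begin{proposition}\label{prop:count}
Assume that $\theta|_{G_p}\ne1$, and put $r=h^1(\Gamma,\bchi)$ and
$s=s(\theta)$. At least $2^{r-1}(2^s-1)$ newforms
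$f\in S_k(N,\psi;\overline{\Q}_p)$ satisfy
$a_\ell(f)\equiv1+\psi(\ell)\ell^{k-1}$ for all primes $\ell\nmid Np$.
\end{proposition}

\begin{proof}
We may assume that $s\ge1$. Let $R$ be the direct sum of the homogeneous parts
of $\widehat R$. By Proposition~\ref{prop:presentation}, it has the form
considered in Proposition~\ref{prop:multiplicity}, and condition (a) holds.
The universal ordinary lift has entries in $R$. As $R_0$ is topologically
generated by traces, Theorem~\ref{thm:inputs}(1) gives condition (c).

To verify (b), let $\alpha\in E^r$ be a common zero of the forms $f_i(x,0)$.
The specialization $x=\alpha$, $y=0$ gives an upper triangular representation
over $E$. By \eqref{eq:trivial}, its diagonal is $(\chi,1)$. Its entry $b$ is a
cocycle, linear in $\alpha$, with $b(\gamma_0)=0$ and $b(\gamma_i)=\alpha_i$.
The space of such $\alpha$ therefore injects into $H^1(\Gamma,E(\chi))$. By
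Lemma~\ref{lem:cohomology}(3), it has dimension at most one, so the $r-1$
forms are independent.

In the same way, a common zero $\beta\in E^s$ of the forms $g_j(0,y)$ gives a
cocycle $c/\chi$ with values in $E(\chi^{-1})$ that vanishes on $G_p$. It is a
coboundary by Lemma~\ref{lem:cohomology}(3), and it is zero because it
vanishes at $\gamma_0$. Thus $\beta=0$, which proves (b).

Let $B$ be as in Proposition~\ref{prop:multiplicity}. Consider an $E$-algebra
homomorphism from $B$ to $E'$ or to $E'[e]/(e^2)$. Some $x_iy_j$ maps to a
unit. We have
\[
 R[1/x_iy_j]=R_0[1/x_iy_j][x_i^{\pm1}],
\]
so the homomorphism extends to $R$ by $x_i\mapsto1$. We obtain a
representation of $\Gamma$, which is continuous because the $R_m$ are finite
$\cO$-modules. Over $E'$ it is absolutely irreducible, because
$b(\gamma_i)c(\delta_j)\ne0$ and $\rho(\gamma_0)$ is diagonal with distinct
eigenvalues. Its trace determines the homomorphism, by \eqref{eq:traces}.

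Lemma~\ref{lem:points} now shows that $B$ has no nonzero tangent vector, so
$B$ is reduced. It also shows that the $\dim_EB$ points of $B$ over
$\overline{\Q}_p$ give distinct newforms satisfying the congruences.
Proposition~\ref{prop:multiplicity} completes the proof.
\end{proof}

We now drop the assumptions \eqref{eq:standing}. By the valence formula, a
nonzero form in $S_k(N,\psi)$ vanishes at $\infty$ to an order between $1$ and
$k\Psi(N)/12$. Hence
\begin{equation}\label{eq:dimension}
 \dim S_k(N,\psi)\le\frac{k\Psi(N)}{12}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:congruences}]
Put $\theta=\omega^{1-k}$, so that $s(\theta)=r_p(A_{p-k})$. We may assume
that $s(\theta)\ge1$. Then $p\ge5$ and $\theta\ne\omega$. Also $\theta$ is not
quadratic, since $\Q(\sqrt{-p})$ has class number less than $p$. Thus
\eqref{eq:standing} holds, and $\theta$ is ramified at $p$. We apply
Proposition~\ref{prop:count} with $N=1$.

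It remains to see that $r-1\ge r_p(A_{p+1-k})$. If $\omega^{2-k}=1$, the right
side is zero. Otherwise, the everywhere unramified classes in
$H^1(\Gamma,\omega^{2-k})$ are exactly those that vanish on $G_p$. By
Poitou--Tate duality, they form the dual of a subspace of
$H^2(\Gamma,\omega^{k-1})$. The latter group has dimension $r-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
For $k=2$, we have $A_{p-2}=0$. For $k\ge4$,
Theorem~\ref{thm:congruences} and \eqref{eq:dimension} give
\[
 2^{\,r_p(A_{p-k})}\le1+e_{p,k}\le1+\frac k{12}.
\]
With \eqref{eq:reflection}, this proves the first assertion. Every index other
than $0$ and $1$ is congruent to $k$ or to $p-k$ for an even $k$ with
$2\le k\le p-3$. This proves the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generators}]
The coinvariants of the $p$-class group of $\Q(\zeta_{p^n})$ under
$\Gal(\Q(\zeta_{p^n})/\Q(\zeta_p))$ are isomorphic to $A$
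\cite[Proposition 13.22]{Wa}. By Nakayama's lemma, the number of generators in
(1) is therefore $\max_jr_p(A_j)$.

The comparison of $K$-theory with \'etale cohomology
\cite[Chapter VI, \S\S8 and 10]{We} gives
\[
 K_{2n}(\Z)/p\simeq H^2_{\text{\'et}}(\Z[1/p],\F_p(n+1))\simeq A_{-n}/p
\]
for odd $p$. This proves (2). For (3), take $n=2m+1$, and apply
Theorem~\ref{thm:rank} with $k=2m+2$ at every odd prime. The $2$-primary part
of $K_{4m+2}(\Z)$ has order at most $2$ \cite[Chapter VI, Theorem 10.1]{We}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
Let $\theta$ be a character of $\Gal(F/\Q)$ with values in a finite field $\F$
of characteristic $p$, and let $N\mid M$ be the prime-to-$p$ part of its
conductor. We show that $2^{s(\theta)}\le p\Psi(N)$. For even $\theta$,
Leopoldt's reflection theorem \cite{Le} gives
$s(\theta)\le s(\omega\theta^{-1})$, and $\omega\theta^{-1}$ has the same $N$.
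It therefore suffices to prove this inequality for all odd characters.

We have $s(\omega)=0$. If $\theta$ is quadratic of discriminant $D<0$, then
$p^{s(\theta)}\le h(D)\le|D|\le pN$. In all other cases \eqref{eq:standing}
holds, and we choose $k$ with $3\le k\le p+1$. We use
Proposition~\ref{prop:count} if $\theta|_{G_p}\ne1$, and
Proposition~\ref{prop:split} if $\theta|_{G_p}=1$. Together with
\eqref{eq:dimension}, they give
\[
 2^{s(\theta)}\le2\bigl(1+\dim S_k(N,\psi)\bigr)
 \le2+\frac{(p+1)\Psi(N)}6\le p\Psi(N).
\]
The statement about generators follows from Nakayama's lemma, because
$\F_p[\Gal(F/\Q)]$ is a product of fields.
\end{proof}

\appendix
\section{Characters that are trivial at \texorpdfstring{$p$}{p}}
\label{app:split}

We keep \eqref{eq:standing} and the notation of Section~\ref{sec:def}, and we
assume that $\theta|_{G_p}=1$. Then $p-1$ divides $k-1$, and
$\bchi=\bar\psi$. The line fixed by $G_p$ in an ordinary representation is no
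longer determined residually, so we include it in the parameter space.

\begin{proposition}\label{prop:split}
If $\theta|_{G_p}=1$, then $2^{s(\theta)-1}\le1+\dim S_k(N,\psi)$.
\end{proposition}

\begin{proof}
We use the presentation of $\widehat U$ in
Proposition~\ref{prop:presentation}. Note that $r'\ge s(\theta)$. Let
$\sigma\in G_p$ be a Frobenius element. The universal lift $\rho$ restricts to
a representation of the maximal pro-$p$ quotient of $G_p$, which is generated
by $\sigma$ and $\tau$. A character of this quotient is unramified if it kills
$\tau$.

Choose homogeneous matrices $M_\sigma$ and $M_\tau$ over $\cO[[z,x,y]]$ that
lift $\rho(\sigma)$ and $\rho(\tau)$. Put $W=\cO[[u]]$, and form the scheme
$X_{W[[z]]}$ of Section~\ref{sec:mult}, with $r'$ variables $y_j$. Homogeneous
matrices act on the vector bundle $V=\cO_X(1)\oplus\cO_X$ over this scheme.
Let $X'$ be the bundle of lines $L\subset V$. Define $Y\subseteq X'$ by
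\[
 f_i+ux_i=0\ \ (i<r),\qquad g_j=0\ \ (j<r'),\qquad M_\sigma L\subseteq L,
 \qquad(M'_\tau-1)V\subseteq L,
\]
where
\[
 M'_\tau=M_\tau+\begin{pmatrix}0&ux_r\\0&0\end{pmatrix}.
\]
Locally, these are $n=(r-1)+(r'-1)+1+2=r+r'+1$ equations. By (X1), the local
rings of $X'$ at closed points are regular of dimension $\dim W+n$. A point of
$Y$ with $u=0$ gives a representation of $\Gamma$, together with a
$G_p$-stable line $L$ such that $V/L$ is unramified.

We check the remaining hypothesis of Lemma~\ref{lem:conservation}, with
$C=P_0^{W[[z]]}$. The image in $\Spec C$ of the fibre $p=u=0$ of $Y$ is
closed. If it contained a nonclosed point, it would contain a prime
$\mathfrak q$ with $\dim C/\mathfrak q=1$. Then $Y$ would have a point over
$\mathfrak q$ with values in a local field $\F'((t))$. The trace of the
resulting representation, and the character of $G_p$ on $V/L$, are continuous
with values in $\F'[[t]]$. By Theorem~\ref{thm:inputs}(1), the trace takes
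values in $\F'$. By \eqref{eq:traces}, the elements $z$ and $x_iy_j$ then lie
in $\mathfrak q$, which is a contradiction. Thus the lemma applies, and the
image of $Y$ in $\Spec C$ is finite over $W$.

Consider the fibre at $w_0=(u)$. Since $\det\rho(\tau)=\chi(\tau)\ne1$, the
line $L$ is the image of $\rho(\tau)-1$. By (X2) and \eqref{eq:traces}, a
point or tangent vector outside $V(I)$ is therefore determined by its trace.
As in the proof of Proposition~\ref{prop:count}, Lemma~\ref{lem:points} shows
that this part of $Y_{w_0}$ is reduced, of degree at most
$\dim S_k(N,\psi)$.

At a point of $Y_{w_0}$ over $V(I)$, we have $c=0$. The class of $b$ is
nonzero, because $x\ne0$ and $b(\gamma_0)=0$. Suppose that $L$ is not the
first coordinate line. Then $a$ is unramified at $p$, so $a=\psi$ and
$d=\eps^{k-1}$ by \eqref{eq:trivial}. The class of $b$ is then a nonzero
element of $H^1(\Gamma,\psi\eps^{1-k})$ that vanishes on $G_p$, contrary to
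Lemma~\ref{lem:cohomology}(3). So $L$ is the first coordinate line, $d=1$, and
$b$ spans $H^1(\Gamma,\chi)$. There is thus at most one such point.

This point is reduced. Indeed, for a first-order deformation of it, $c/\chi$
is a cocycle with values in $\chi^{-1}$. Its class vanishes on $G_p$, because
$L$ deforms. Lemma~\ref{lem:cohomology}(3) and the condition $c(\gamma_0)=0$
give $c=0$. Then $L$ remains the first coordinate line, and $d=1$ by
\eqref{eq:trivial}. Finally, $b$ is determined up to a scalar, so the point
$x\in\mathbb P^{r-1}$ does not move. We conclude that
\begin{equation}\label{eq:split-degree}
 \deg Y_{w_0}\le1+\dim S_k(N,\psi).
\end{equation}

Now let $w=(p)$, and consider the points of $Y_w$ over $V(I)$. There $M'_\tau$
is upper triangular, with diagonal entries $(1+z)^{-1}$ and $1+z$. It has the
eigenvalue $1$, so $z=0$. The $f_i$ vanish when $p$, $z$ and $y$ do, so
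$x=[0:\dots:0:1]$. With $x_r=1$, the upper right entry of $M'_\tau$ lies in
$u+\F$ and is nonzero. Hence $L$ is the first coordinate line. These values do
satisfy all the equations. Thus $Y_w$ has exactly one point $\xi$ over $V(I)$.
It is isolated, since the image of $Y_w$ in $\Spec C$ is finite and discrete.

The ring $\cO_{X',\xi}/p$ is regular, by the argument for (X1) applied modulo
$p$. It has dimension $n$, by the proof of Lemma~\ref{lem:conservation}, and
our $n$ equations form a system of parameters in it. Each $g_j$ has the form
$\sum_lh_ly_l$ with $h_l\in(p,z)+I$. Hence the $r'-1$ equations $x_rg_j$ lie in
the square of the maximal ideal. The colength of a system of parameters is at
least the product of their orders \cite[Theorem 14.9]{Mat}. Therefore
$\cO_{Y_w,\xi}$ has length at least $2^{r'-1}\ge2^{s(\theta)-1}$. The
proposition follows from Lemma~\ref{lem:conservation} and
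\eqref{eq:split-degree}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} J. Bella\"iche and G. Chenevier, \emph{Families of Galois
representations and Selmer groups}, Ast\'erisque \textbf{324} (2009).

\bibitem{Bo} G. B\"ockle, \emph{A local-to-global principle for deformations
of Galois representations}, J. Reine Angew. Math. \textbf{509} (1999).

\bibitem{CE} F. Calegari and M. Emerton, \emph{On the ramification of Hecke
algebras at Eisenstein primes}, Invent. Math. \textbf{160} (2005).

\bibitem{Ca} H. Carayol, \emph{Sur les repr\'esentations $l$-adiques
associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup.
(4) \textbf{19} (1986).

\bibitem{Chen} E. Chen et al., \emph{Almost all primes are partially regular},
arXiv:2602.05090.

\bibitem{DEKM} M. Dutour Sikiri\'c, P. Elbaz-Vincent, A. Kupers and
J. Martinet, \emph{Voronoi complexes in higher dimensions, cohomology of
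$\GL_N(\Z)$ for $N\ge8$ and the triviality of $K_8(\Z)$}, arXiv:1910.11598.

\bibitem{EGPZ} M. Emerton, T. Gee, L. Pan and X. Zhu, \emph{Prescribed lifts
of $2$-dimensional representations}, arXiv:2606.25485.

\bibitem{GT} X. Guo and Z. Tao, \emph{Density of vanishing of certain
eigenspaces of cyclotomic class groups}, arXiv:2609.13932.

\bibitem{HP} G. Harder and R. Pink, \emph{Modular konstruierte unverzweigte
abelsche $p$-Erweiterungen von $\Q(\zeta_p)$ und die Struktur ihrer
Galoisgruppen}, Math. Nachr. \textbf{159} (1992).

\bibitem{HHO} W. Hart, D. Harvey and W. Ong, \emph{Irregular primes to two
billion}, Math. Comp. \textbf{86} (2017).

\bibitem{KW} C. Khare and J.-P. Wintenberger, \emph{On Serre's conjecture for
$2$-dimensional mod $p$ representations of $\Gal(\overline{\Q}/\Q)$}, Ann. of
Math. (2) \textbf{169} (2009).

\bibitem{Ku92} M. Kurihara, \emph{Some remarks on conjectures about cyclotomic
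fields and $K$-groups of $\Z$}, Compositio Math. \textbf{81} (1992).

\bibitem{Ku93} M. Kurihara, \emph{Ideal class groups of cyclotomic fields and
modular forms of level $1$}, J. Number Theory \textbf{45} (1993).

\bibitem{Le} H.-W. Leopoldt, \emph{Zur Struktur der $l$-Klassengruppe
galoisscher Zahlk\"orper}, J. Reine Angew. Math. \textbf{199} (1958).

\bibitem{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge
University Press, 1986.

\bibitem{Ma} B. Mazur, \emph{Deforming Galois representations}, in Galois
groups over $\Q$, Springer, 1989.

\bibitem{MW} B. Mazur and A. Wiles, \emph{Class fields of abelian extensions
of $\Q$}, Invent. Math. \textbf{76} (1984).

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of
number fields}, 2nd ed., Springer, 2008.

\bibitem{NT} J. Newton and J. A. Thorne, \emph{Adjoint Selmer groups of
automorphic Galois representations of unitary type}, J. Eur. Math. Soc.
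\textbf{25} (2023).

\bibitem{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually
reducible case}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem{Ri} K. A. Ribet, \emph{A modular construction of unramified
$p$-extensions of $\Q(\mu_p)$}, Invent. Math. \textbf{34} (1976).

\bibitem{Sa} T. Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent.
Math. \textbf{129} (1997).

\bibitem{SW97} C. M. Skinner and A. J. Wiles, \emph{Ordinary representations
and modular forms}, Proc. Natl. Acad. Sci. USA \textbf{94} (1997).

\bibitem{SW99} C. M. Skinner and A. J. Wiles, \emph{Residually reducible
representations and modular forms}, Publ. Math. Inst. Hautes \'Etudes Sci.
\textbf{89} (1999).

\bibitem{So79} C. Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps
de nombres et cohomologie \'etale}, Invent. Math. \textbf{55} (1979).

\bibitem{So99} C. Soul\'e, \emph{Perfect forms and the Vandiver conjecture},
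J. Reine Angew. Math. \textbf{517} (1999).

\bibitem{WWE} P. Wake and C. Wang-Erickson, \emph{Ordinary
pseudorepresentations and modular forms}, Proc. Amer. Math. Soc. Ser. B
\textbf{4} (2017).

\bibitem{WE} C. Wang-Erickson, \emph{Deformations of residually reducible
Galois representations via $A_\infty$-algebras}, arXiv:1809.02484.

\bibitem{Wa} L. C. Washington, \emph{Introduction to cyclotomic fields}, 2nd
ed., Springer, 1997.

\bibitem{We} C. A. Weibel, \emph{The $K$-book}, American Mathematical Society,
2013.

\bibitem{Zh} X. Zhang, \emph{Modular points and dimensions of Eisenstein
deformation spaces}, arXiv:2512.21249.

\end{thebibliography}

\end{document}
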